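\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dg}{{\rm d}}
\newcommand{\od}{{\rm od}}
\newcommand{\tE}{\tilde E}
\newcommand{\tJ}{\tilde J}
\newcommand{\ua}{u^\ep_{\rm app}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}

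\title{High frequency limit of the Maxwell-Bloch model without relaxation:
convergence to Einstein's rate equations and radiative transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the three-dimensional Maxwell equations coupled to the Bloch equations of an inhomogeneously broadened medium of $N$-level atoms. There is no relaxation term: energy is conserved and each atom evolves unitarily. The initial field is a Gaussian random wave of wavelength $\ep$ and amplitude one, and the dipole coupling has size $\sqrt\ep$.

We prove that, as $\ep\to0$, the populations obey Einstein's rate equations, while the Wigner measure of the field solves a polarized radiative transfer equation whose gain and dispersion are determined by the populations. The limit is nonlinear and irreversible. Convergence holds on every bounded time interval, for large and spatially inhomogeneous data, with a polynomial rate.

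The main step is a stability estimate with constant $\exp(C|\log\ep|^{5/6})$, where a direct energy estimate gives $\exp(C/\sqrt\ep)$. It rests on a nonlinear Plancherel inequality with respect to the atomic frequencies.
\end{abstract}

\tableofcontents

\section{Introduction}

The exchange of energy between light and atoms has two standard descriptions. In the Maxwell-Bloch system, a classical field drives the density matrix of the atoms, which in turn radiate. In Einstein's theory \cite{Ein,Lou}, atoms jump between levels at rates proportional to the spectral intensity of the light, and this intensity is absorbed or amplified along rays. The first model is conservative, whereas the second produces entropy. The question is whether the second follows from the first.

Existing mathematical answers insert irreversibility into the Bloch equation, through a phenomenological damping of the coherences. For a prescribed field, rate equations are obtained in this way in \cite{BCD,BCDG}. The closest work to ours is that of Castella and Dumas \cite{CD}, who treat the coupled nonlinear problem. For quasi-periodic data they prove convergence, locally in time, to a Schr\"odinger equation for the field and a Boltzmann (rate) equation for the populations. Their damping rate is as large as the atomic frequencies. They observe that no theory prescribes its size, and that their stability theorem needs it at full strength. The recent averaging results of \cite{KK} concern a damped and driven single-mode model.

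Physics suggests that damping is unnecessary when the light is incoherent: see \cite{Lou,ACT} for one atom, and \cite{CZ} for a formal derivation of the equation of transfer. For a \emph{prescribed} random field, this belongs to the classical theory of random differential equations \cite{Kha}. Linear Boltzmann equations have likewise been derived for a particle in a prescribed random potential \cite{Spo,EY}. The self-consistent problem is harder, because the atoms change the field by an amount of order one, and the field is then correlated with the whole past of the medium. Long time kinetic limits of nonlinear conservative systems are known for the cubic Schr\"odinger equation with spatially homogeneous statistics \cite{DH} and for hard spheres \cite{DHM}. For spatially inhomogeneous waves, see \cite{ACG}, which stops short of the kinetic time. These proofs use diagrammatic expansions.

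Here we derive the coupled Einstein and radiative transfer equations from the Maxwell-Bloch system with no relaxation at all. We use the weak coupling scaling of \cite{CD}, and reach arbitrary macroscopic times. Randomness enters only through the initial field. To our knowledge, this is the first rigorous derivation of these coupled equations from a conservative model of light and matter. The proof is a stability argument around a Gaussian approximate solution, and uses no diagrams.

\section{Presentation of the results}

\subsection{The model}

Fix $N\ge2$ and a Hermitian $N\times N$ matrix $\Gamma$ with zero diagonal. An atom of type $(\omega,p)\in\R^N\times\R^3$ has free Hamiltonian $\Omega={\rm diag}(\omega_1,\dots,\omega_N)$ and dipole operator $p\,\Gamma$. We write $\omega_{jl}=\omega_j-\omega_l$.

The medium is \emph{inhomogeneously broadened}: the levels vary from one atom to another, and have a smooth distribution. The vector $\omega$ ranges over a compact set $K\subset\R^N$ on which the $\omega_{jl}$, $j>l$, are positive and pairwise distinct. The vector $p$ is distributed according to an arbitrary probability measure $\lambda$ on $\{|p|\le1\}$. We let $m$ be the finite measure $dm={\bf 1}_K\,d\omega\,d\lambda(p)$.

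The unknowns are the electromagnetic field $u=(B,E)(t,x)\in\R^6$, $x\in\R^3$, and the Hermitian matrix $\rho(t,x,\omega,p)$. The trace of $\rho$ is the density of atoms of type $(\omega,p)$ at $x$.

\subsection{The scaling}

As in \cite{CD}, frequencies have size $1/\ep$ and the dipole operator has size $\sqrt\ep$. We scale all space directions alike, since light will travel in all directions. The system is
\begin{equation}\label{MB}
\left\{
\begin{aligned}
&\dt B+\curl E=0,\qquad \dt E-\curl B=-\dt P,\qquad P=\sqrt\ep\int p\,\Tr(\Gamma\rho)\,dm,\\
&\dt\rho=-\frac i\ep[\Omega,\rho]+\frac i{\sqrt\ep}\,(p\cdot E)\,[\Gamma,\rho].
\end{aligned}\right.
\end{equation}
We abbreviate the first line as $\cM u=-(0,J)$, where
\[
J=\dt P=\ep^{-1/2}\int p\,\Tr\big(i[\Omega,\Gamma]\rho\big)\,dm .
\]
Our initial $\rho$ will be bounded and compactly supported. Since the Bloch flow is unitary, two fields produce currents with $|J-J'|(t,x)\le C\ep^{-1}\int_0^t|E-E'|(s,x)\,ds$. Picard iteration therefore gives, for each $\ep$ and each $u(0)\in L^2$, a unique global solution with $u\in\mathcal C(\R_+,L^2)$. The energy $\frac12\|u\|_{L^2}^2+\iint\Tr(\Omega\rho)\,dm\,dx$ is conserved. Hence, uniformly in $\ep$,
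\begin{equation}\label{energy}
\|u(t)\|_{L^2}^2\le\|u(0)\|_{L^2}^2+C .
\end{equation}

\subsection{Description of the results}

\paragraph{The data.}
Let $Z$ be a column of three independent circular complex Gaussian white noises on $\R^3$. If $b(t,x,k)$ is a matrix with three columns, set
\[
\cZ[b](t,x)=\sqrt2\,\re\int b(t,x,k)\,e^{i(k\cdot x-|k|t)/\ep}\,Z(dk),
\qquad\text{so that}\qquad \E|\cZ[b]|^2=\int|b|^2dk .
\]
Let $\hat k=k/|k|$, and let $\Pi=1-\hat k\otimes\hat k$. We fix
\begin{equation}\label{prof0}
a^0\in\mathcal C_c^\infty\big(\R^3\times(\R^3\setminus\{0\}),\C^{3\times3}\big),\quad \Pi a^0=a^0,
\qquad n^0\in\mathcal C_c^\infty(\R^3\times\R^N,\R_+^N),
\end{equation}
with $n^0$ supported in $\R^3\times K$. Vectors of populations are identified with diagonal matrices. The initial data are
\begin{equation}\label{data}
u^\ep|_{t=0}=\cZ[(\hat k\times a^0,a^0)]\big|_{t=0}+\delta^\ep,\qquad \rho^\ep|_{t=0}=n^0 .
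\end{equation}
Here $\delta^\ep$ is a random element of $L^2(\R^3)$, which may depend on $Z$ in any way. The constraints ${\rm div}\,B={\rm div}(E+P)=0$ can be met with $\E\|\delta^\ep\|_{L^2}^2=O(\ep^2)$: replace each $\cZ[b]$ by $\ep\curl\cZ[i|k|^{-2}k\times b]$.

\paragraph{The limiting dynamics (1) - the populations.}
The limit is described by populations $n(t,x,\omega,p)$ and an amplitude $a(t,x,k)$, with coherence matrix $W=aa^*$. The populations solve Einstein's rate equations
\begin{equation}\label{rate}
\dt n_j=\sum_{l\ne j}R_{jl}\,(n_l-n_j),\qquad
R_{jl}=\pi|\Gamma_{jl}|^2\int_{|k|=|\omega_{jl}|}p\cdot W(t,x,k)p\;dS(k).
\end{equation}
These are the golden rule rates for absorption and stimulated emission. There is no spontaneous emission, the field being classical.

\paragraph{The limiting dynamics (2) - the field.}
Define the inversion and the complex gain at frequency $\nu>0$ by
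\begin{align}
D(t,x,\nu)&=\sum_{j>l}|\Gamma_{jl}|^2\int(n_j-n_l)\;p\otimes p\;\delta(\omega_{jl}-\nu)\,dm,\notag\\
G(t,x,\nu)&=\frac\pi2\,\nu D(t,x,\nu)+i\;{\rm p.v.}\!\int_0^\infty\frac{\nu\nu'D(t,x,\nu')}{\nu^2-\nu'^2}\,d\nu' .\label{gain}
\end{align}
With $G$ evaluated at $\nu=|k|$, the amplitude solves
\begin{equation}\label{amp}
(\dt+\hat k\cdot\nabla_x)\,a=\Pi\,G\,a .
\end{equation}
Thus $W$ solves the radiative transfer equation
\begin{equation}\label{RT}
(\dt+\hat k\cdot\nabla_x)\,W=\Pi GW+WG^*\Pi ,
\end{equation}
and \eqref{rate}, \eqref{RT} form a closed system. Theorem~\ref{ThPro} gives a global smooth solution $(a,n)$ with data $(a^0,n^0)$.

\paragraph{Main result.}
Define the Gaussian field
\begin{equation}\label{uapp}
\ua=\cZ[(\hat k\times a,a)].
\end{equation}
Suppose for instance that $\E\|\delta^\ep\|^2_{L^2}=O(\ep^{1/10})$. {\bf Theorem~\ref{ThMain}} shows that, for every $T>0$ and every test matrix $\varphi\in L^2(dx\,dm)$,
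\[
\E\sup_{t\le T}\|u^\ep-\ua\|^2_{L^2}
+\sup_{t\le T}\E\Big|\iint\Tr\big(\varphi\,(\rho^\ep-n)\big)\,dm\,dx\Big|^2=O(\ep^{1/11}).
\]
It also shows that the Wigner distribution of the field converges in probability to the measure given by $W$. No smallness is assumed, and the medium may be inverted.

The convergence of $\rho^\ep$ cannot be strong. Indeed $\Tr(\rho^\ep)^2$ is constant in time, so that
\[
\E\|\rho^\ep(t)-n(t)\|^2_{L^2(dx\,dm)}\longrightarrow\|n^0\|^2-\|n(t)\|^2
=\int_0^t\!\!\iint\sum_{j\neq l}R_{jl}(n_j-n_l)^2\,dm\,dx\,ds .
\]
The dissipation in \eqref{rate} is exactly the defect of compactness of the unitary dynamics.

The result does not contain that of \cite{CD}, which concerns coherent beams and identical atoms. Without damping, some change of setting is needed, since a resonant monochromatic field produces Rabi oscillations.

\paragraph{Method of proof.}
We let the Gaussian field drive the Bloch equation exactly, and expand the resulting current in Wiener chaoses. The first chaos yields the gain $G$. We do not show that the higher chaoses are small. We show that they decorrelate in space too quickly to radiate. This gives an approximate solution whose error is a small power of $\ep$.

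We then need a stability constant of size $\ep^{-o(1)}$. A perturbation $f$ of the field acts on the atoms like a nonlinear Fourier transform from $t$ to $\omega/\ep$, and Plancherel's theorem absorbs the singular factor $\ep^{-1/2}$. However, logarithmic divergences are a known feature of nonlinear Fourier analysis in $L^2$ \cite{MTT,Den}. A growth rate $C|\log\ep|$ would give the factor $\ep^{-CT}$, and hence only short times. We bring the rate down to $C|\log\ep|^{5/6}$, by means of a random operator bound (Lemma~\ref{LemOp}) and a cancellation in the energy transferred to the atoms (Lemma~\ref{LemFree}).

\subsection{Outline of the paper}

Section~\ref{SecAnsatz} defines the Ansatz and records its Gaussian properties. In Section~\ref{SecExp} we derive the profile equations and solve them. Section~\ref{SecCV} estimates the residual and proves stability. Section~\ref{SecTwo} writes out the limit for two-level atoms. The main statement is Theorem~\ref{ThMain}.

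\section{The Ansatz}\label{SecAnsatz}

Fix $T\ge1$. Throughout, $\ep$ is small and
\[
L=|\log\ep|,\qquad \langle s\rangle=1+|s|,\qquad \tn{F}^2=\E\int_0^T\|F(t)\|_{L^2(\R^3)}^2\,dt .
\]
Constants depend only on $T$, the model and the profiles. Matrices carry the Hilbert-Schmidt norm, which is invariant under multiplication by unitary matrices. The subscripts $\dg$ and $\od$ denote diagonal and off-diagonal parts, and $\mathfrak H$ is the real Hilbert space of Hermitian matrices.

Until Section~\ref{SecSolve}, $a$ is any smooth, compactly supported function on $[0,T+1]\times\R^3\times(\R^3\setminus\{0\})$ with $\Pi a=a$. The vector $n$ is the solution of \eqref{rate} with $W=aa^*$ and $n(0)=n^0$.

Let $a^\ep$ be the projection of $a$, in the variable $\hat k$, onto the spherical harmonics of degree at most $\ep^{-1/300}$. It is supported in a fixed ball in $x$ and a fixed annulus in $k$, and $a^\ep-a=O(\ep^\infty)$ with all its derivatives. Our Ansatz for the field is
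\[
\tilde u=(\tilde B,\tE)=\cZ[(\hat k\times a^\ep,a^\ep)] .
\]
By Sobolev embedding, $\tilde u$ is almost surely smooth and $\E\sup_t\|\tilde u-\ua\|^2_{L^2}=O(\ep^\infty)$. Our Ansatz for matter is the \emph{exact} solution $\tilde\rho$ of the Bloch equation with field $\tE$ and initial value $n^0$. Its polarization and current are $\tilde P$ and $\tJ$.

\paragraph{$\bullet$ Interaction picture.}
Set
\[
\sigma=e^{it\Omega/\ep}\rho\,e^{-it\Omega/\ep},\qquad
\Gamma_t=e^{it\Omega/\ep}\,\Gamma e^{-it\Omega/\ep},\qquad
\Gamma'_t=i[\Omega,\Gamma_t],\qquad \cL_t=i[\Gamma_t,\cdot\,].
\]
The operator $\cL_t$ is skew-symmetric on $\mathfrak H$. For any field $E$,
\begin{equation}\label{inter}
\dt\sigma=\ep^{-1/2}(p\cdot E)\,\cL_t\sigma,\qquad J=\ep^{-1/2}\int p\,\Tr(\Gamma'_t\sigma)\,dm .
\end{equation}
Let $A(t,s)$ be the propagator of \eqref{inter} for $E=\tE$. It acts by conjugation with a unitary matrix, and $\tilde\sigma(t)=A(t,0)n^0$.

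\paragraph{$\bullet$ Correlations in time.}
At a fixed point $x$, the covariance of $\tE$ is
\begin{equation}\label{cov}
c(t,s)=\re\int a^\ep(t)a^\ep(s)^*e^{-i|k|(t-s)/\ep}\,dk,\qquad |c(t,s)|\le C\langle(t-s)/\ep\rangle^{-3}.
\end{equation}
The bound follows by integration by parts in $|k|$. Let $\Psi$ be a $\mathcal C^1$ functional of the path $\tE(\cdot,x)$, with bounded functional derivative $\nabla_s\Psi=\delta\Psi/\delta\tE(s)$. Gaussian integration by parts reads
\begin{equation}\label{IBP}
\E[\tE(t)\Psi]=\int c(t,s)\,\E[\nabla_s\Psi]\,ds .
\end{equation}
Equivalently, the first Wiener chaos component of $\Psi$ is $\int\E[\nabla_s\Psi]\cdot\tE(s)\,ds$. Duhamel's formula gives, for $s\le t$,
\begin{equation}\label{DA}
\nabla_{s'}A(t,s)=\ep^{-1/2}\,p\;{\bf 1}_{s<s'<t}\;A(t,s')\cL_{s'}A(s',s).
\end{equation}

\paragraph{$\bullet$ Correlations in space.}
The chaos components of a function of $\tE(\cdot,x)$ are again functions of $\tE(\cdot,x)$. The next lemma is a form of Gebelein's inequality; see \cite{Jan} for these Gaussian tools.

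\begin{lemma}\label{LemDec}
Let $\varrho(z)=\min(1,C\ep^{0.99}/|z|)$. Let $F,F'$ be square integrable functions of $\tE(\cdot,x)$ and $\tE(\cdot,x')$ respectively, whose chaos components of order less than $r$ vanish. Then
\[
|\E F\overline{F'}|\le\varrho(x-x')^r\,(\E|F|^2)^{1/2}(\E|F'|^2)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $d=\ep^{-1/300}$. The components of $\tE(t,x)$ belong to the closed Gaussian space $\mathcal H_x$ of variables $\sqrt2\re\int e^{ik\cdot x/\ep}\psi(k)\cdot Z(dk)$, where $\psi\in L^2$ is supported in the fixed annulus and has degree at most $d$ on each sphere.

For functions $\psi,\psi'$ of degree at most $d$ on $S^2$, Bernstein's inequalities give $\|\psi\cdot\overline{\psi'}\|_{\mathcal C^1}\le Cd^3\|\psi\|_{L^2}\|\psi'\|_{L^2}$. One integration by parts in $\theta\cdot z/|z|$ gives $|\int_{S^2}g(\theta)e^{iz\cdot\theta}d\theta|\le C\|g\|_{\mathcal C^1}/|z|$. Integrating in $|k|$, we find that the orthogonal projections onto $\mathcal H_x$ and $\mathcal H_{x'}$ have a product of norm at most $\varrho(x-x')$.

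The chaos of order $j$ over $\mathcal H_x$ is its $j$-th symmetric tensor power, so the corresponding norm there is at most $\varrho^j$. Sum over $j\ge r$ and use the Cauchy-Schwarz inequality.
\end{proof}

\section{Expansions and approximate solution}\label{SecExp}

\subsection{Profile equations: the populations}

Fix $(x,\omega,p)$, and set
\[
\kappa(t,\tau)=\int p\cdot W(t,x,k)p\,\cos(|k|\tau)\,dk,\qquad
\cK(t)=\int_0^\infty\kappa(t,\tau)\,\cL_0\cL_{-\ep\tau}\,d\tau .
\]
The operator $\cK$ is independent of $\ep$ and smooth in $(t,x,\omega)$. For $\omega\in K$, the eigenspaces of ${\rm ad}_\Omega=[\Omega,\cdot\,]$ are the space of diagonal matrices and the lines spanned by the off-diagonal matrix units. Its eigenvalues are uniformly separated on $K$. Let $\bar\cK$ be the block diagonal part of $\cK$ in this decomposition, and let $\bar A(t,s)$ be the propagator of $\bar\cK$.

For diagonal $n$ and $\tau=(t-s)/\ep$, a direct computation gives
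\begin{equation}\label{LL}
(\cL_t\cL_sn)_{jj}=2\sum_l|\Gamma_{jl}|^2\cos(\omega_{jl}\tau)\,(n_l-n_j).
\end{equation}
Moreover $\int_0^\infty\kappa\cos(\nu\tau)\,d\tau=\frac\pi2\int_{|k|=\nu}p\cdot Wp\,dS$ for $\nu>0$. So on diagonal matrices $\bar\cK$ is the generator of \eqref{rate}, and $\bar A(t,0)n^0=n(t)$. On each off-diagonal entry, $\bar A(t,s)$ is multiplication by a smooth function of $(t,s,x,\omega)$ which equals $1$ when $t=s$.

\begin{lemma}\label{LemAv}
Let $\mathcal Q$ be a deterministic linear operator on $\mathfrak H$. Uniformly in $(x,\omega,p)$ and $0\le s\le t\le T$,
\[
\E\big[A(t,s)\,\mathcal Q\,A(s,0)\big]=\bar A(t,s)\,\mathcal Q\,\bar A(s,0)+O(\ep\|\mathcal Q\|).
\]
In particular $\E\tilde\sigma(t)=n(t)+O(\ep)$.
\end{lemma}

\begin{proof}
Assume $\|\mathcal Q\|\le1$. Let $\Psi$ be a product of a bounded number of propagators $A$ and of bounded deterministic operators. By \eqref{cov}--\eqref{DA}, $\E[\tE(t')\Psi]=O(\sqrt\ep)$ for every $t'$. By \eqref{inter}, $\E\Psi$ is therefore Lipschitz in the time arguments of the propagators, uniformly in $\ep$.

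Let $y(t)$ be the expectation in the statement. For $s\le t'\le t$, move $t'$ to $t$ in the propagators while keeping $\cL_{t'}$ fixed. This gives
\[
\E\big[A(t,t')\cL_{t'}A(t',s)\mathcal QA(s,0)\big]=\cL_{t'}\,y(t)+O(t-t').
\]
Now differentiate $y$ and apply \eqref{IBP}. Bounding the contribution of $t'<s$ by \eqref{cov}, we obtain
\[
y'(t)=\frac1\ep\int_s^t\big(p\cdot c(t,t')p\big)\,\cL_t\cL_{t'}\,dt'\;y(t)+O\big(\ep+\langle(t-s)/\ep\rangle^{-2}\big).
\]
Since $p\cdot c(t,t-\ep\tau)p=\kappa(t,\tau)+O(\ep\langle\tau\rangle^{-2})$, this becomes
\[
y'=e^{it\,{\rm ad}_\Omega/\ep}\,\cK(t)\,e^{-it\,{\rm ad}_\Omega/\ep}\,y+O\big(\ep+\langle(t-s)/\ep\rangle^{-2}\big).
\]
Write Duhamel's formula with respect to $\bar A$. The remainder contributes $O(\ep)$. So do the blocks of $\cK-\bar\cK$, after one integration by parts, because they oscillate at frequencies of size $1/\ep$ and $y'=O(1)$. Thus $y(t)=\bar A(t,s)y(s)+O(\ep)$. Finally $y(s)=\mathcal Q\,\E A(s,0)$, and the same argument on $[0,s]$ gives $\E A(s,0)=\bar A(s,0)+O(\ep)$.
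\end{proof}

\subsection{Profile equations: the field}

Write $\tJ=\tJ_0+\tJ_1+\tJ_{\ge2}$ according to the order of the chaos.

\begin{prop}\label{PropLin}
We have $\tn{\tJ_0}+\tn{\tJ_1+\cZ[2Ga]}\le C\sqrt\ep$.
\end{prop}

\begin{proof}
All terms vanish for $x$ outside a fixed ball. Since $\Tr(\Gamma'_tn)=0$, Lemma~\ref{LemAv} gives $\tJ_0=O(\sqrt\ep)$. By \eqref{IBP}, \eqref{DA} and the same lemma, $\tJ_1(t)=\int_0^t\chi(t,s)\tE(s)\,ds$, where
\[
\chi(t,s)=\frac1\ep\int p\otimes p\;\Tr\big(\Gamma'_t\,\bar A(t,s)\cL_sn(s)\big)\,dm+O(1).
\]
The integrand is a sum of exponentials $e^{i\omega_{jl}(t-s)/\ep}$, $j\ne l$, whose coefficients are smooth and compactly supported in $\omega$. Replace $\bar A(t,s)$ by $1$ and $n(s)$ by $n(t)$. The coefficients change by $O(t-s)$ in $\mathcal C^1_\omega$, so one integration by parts in $\omega$ shows that $\chi$ changes by $O(1)$. Using $\Tr(\Gamma_t'\,\cdot)=\Tr(\Omega\,\cL_t\,\cdot)$ and \eqref{LL}, we get
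\[
\chi(t,s)=-\frac2\ep\,\Theta\Big(t,x,\frac{t-s}\ep\Big)+O(1),\qquad
\Theta(t,x,\tau)=\int_0^\infty\nu\cos(\nu\tau)D(t,x,\nu)\,d\nu .
\]
By \eqref{cov}, a bounded deterministic kernel applied to $\tE$ gives a variable of variance $O(\ep)$. The matrix $\Theta$ is real and rapidly decreasing in $\tau$, and \eqref{gain} says that $G(\nu)=\int_0^\infty\Theta(\tau)e^{i\nu\tau}d\tau$. The main term of $\tJ_1$ is therefore
\[
-2\,\cZ\Big[\int_0^{t/\ep}\Theta(t,x,\tau)\,e^{i|k|\tau}a^\ep(t-\ep\tau)\,d\tau\Big]
=-\cZ\big[2Ga+O(\ep+\langle t/\ep\rangle^{-1})\big].\qedhere
\]
\end{proof}

Define the residual $r^\ep=\cM\tilde u+(0,\tJ)$. Let $M(k)(B,E)=(k\times E,-k\times B)$. This matrix is symmetric, with eigenvalues $0$ and $\pm|k|$, and
\[
\cM\,\cZ[b]=\cZ\big[\cM b+i\ep^{-1}(M(k)-|k|)\,b\big].
\]
The kernel of $M(k)-|k|$ consists of the vectors $(\hat k\times e,e)$ with $e\perp k$. Proposition~\ref{PropLin} thus gives, in the norm $\tn\cdot$,
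\begin{equation}\label{res}
r^\ep=\cZ[b]+(0,\tJ_{\ge2})+O(\sqrt\ep),\qquad b=\cM(\hat k\times a,a)-(0,2Ga).
\end{equation}
Column by column, the scalar product of $b$ with $(\hat k\times e,e)$ is $2e\cdot\big((\dt+\hat k\cdot\nabla_x)a-Ga\big)$. So \eqref{amp} is exactly the condition for $b$ to lie in the range of $M(k)-|k|$. When it holds, $b=i(M(k)-|k|)b^1$ with $b^1$ smooth and compactly supported, and
\begin{equation}\label{corr}
\cZ[b]=\ep\,\cM\cZ[b^1]-\ep\,\cZ[\cM b^1].
\end{equation}

\subsection{Solving the profile equations}\label{SecSolve}

\begin{theo}\label{ThPro}
For data \eqref{prof0}, the system \eqref{rate}, \eqref{amp} has a unique global solution which, on bounded time intervals, is compactly supported and smooth in $(t,x,k,\omega)$, uniformly in $p$. It satisfies $\Pi a=a$, and $a$ vanishes near $k=0$.
\end{theo}

\begin{proof}
Fix an integer $s\ge N+4$. We seek $a\in H^s_{x,k}$ supported in a fixed annulus in $k$, and $n\in H^s_{x,\omega}$ supported in ${\rm supp}\,n^0$ and continuous in $p$. Norms of $n$ include a supremum over $p$.

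On these supports, the linear maps $W\mapsto R_{jl}$ and $n\mapsto D$ are bounded in $H^s$ and in $L^\infty$, as one sees in polar and linear coordinates. The map $D\mapsto G$ is made of multiplication by $\nu$, even extension and a Hilbert transform, so it is bounded in $H^s$. Free transport is bounded on $H^s$, locally uniformly in time. Picard iteration gives a unique local solution. The support of $a$ propagates at speed one, and $(1-\Pi)a$ is freely transported, hence zero.

The rates $R_{jl}$ are symmetric and nonnegative, so $0\le n_j\le\max_ln^0_l$. Hence $G+G^*=\pi\nu D$ is bounded. Since $(\dt+\hat k\cdot\nabla_x)|a|^2=\Tr(a^*(G+G^*)a)$, we get $|a|\le Ce^{Ct}$.

Put $y=2+\|a\|_{H^s}+\|n\|_{H^s}$. Splitting the integral in \eqref{gain} at $|\nu-\nu'|=1/y$ gives $\|G\|_{L^\infty}\le C\log y$. The inequality $\|fg\|_{H^s}\le C(\|f\|_{L^\infty}\|g\|_{H^s}+\|f\|_{H^s}\|g\|_{L^\infty})$ then yields $y(t)\le C+C\int_0^ty\log y$ on bounded time intervals. As in \cite{BG}, this excludes blow-up. Since $s$ is arbitrary, the solution is smooth.
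\end{proof}

From now on, $(a,n)$ is this solution.

\section{Convergence}\label{SecCV}

\subsection{Dyadic estimates}\label{SecDy}

We use repeated bisection, as in the sewing arguments of rough path theory \cite{Lyo,FPM}. Let $I_0\subset[0,T+1]$ be an interval. Let $\cD(I_0)$ consist of $I_0$ and of all intervals obtained from it by repeated bisection. When $I$ is understood, subscripts $-$ and $+$ refer to its left and right halves. We write $\|f\|_I$ for the norm of $L^2(I)$.

Let $\dot X,\dot Y\in L^1(I_0,\mathfrak H)$ depend on the parameters $(\omega,p)$. Put $X_I=\int_I\dot X$ and $Y_I=\int_I\dot Y$. Let $V_I(t)$ solve $\dot V=i\dot XV$ with value $1$ at the left end of $I$, and let $V_I$ be its value at the right end. Define
\[
H_I(X,Y)=\int_IV_I(t)^*\,\dot Y(t)\,V_I(t)\,dt-Y_I .
\]
We have $V_I=V_+V_-$ and $H_I=H_-+V_-^*H_+V_-+V_-^*Y_+V_--Y_+$. Hence
\begin{equation}\label{sew}
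|H_I|\le|H_-|+|H_+|+2\,|Y_+|\,|V_--1| .
\end{equation}

For $f\in L^2(I_0,\R^3)$ and $\Lambda\ge\ep$, we write $X\prec_f\Lambda$ if
\[
\|X_I\|_{L^2(m)}\le C\min\big(\Lambda,\sqrt{|I|/\ep}\,\big)\,\|f\|_I\qquad\text{for all }I\in\cD(I_0).
\]
This notation applies to any family indexed by $\cD(I_0)$. There are $O(L)$ generations with $|I|\ge\ep^3$, and the others give a geometric series. So $X\prec_f\Lambda$ implies
\begin{equation}\label{sq}
\int\sum_{I'\in\cD(I)}|X_{I'}|^2\,dm\le C\min(L\Lambda^2,|I|/\ep)\,\|f\|_I^2 .
\end{equation}
The basic examples are
\begin{equation}\label{free}
\dot X^0=\ep^{-1/2}(p\cdot f)\,\Gamma_t,\qquad \dot Y^0=\ep^{-1/2}(p\cdot f)\,\Gamma'_t=i[\Omega,\dot X^0].
\end{equation}
Up to bounded factors, the entries of $X^0_I$ and $Y^0_I$ are $\ep^{-1/2}\int_I(p\cdot f)e^{i\omega_{jl}t/\ep}dt$ with $j\neq l$. Plancherel's theorem in $\omega_j$ and the Cauchy-Schwarz inequality show that $X^0,Y^0\prec_f1$.

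\begin{lemma}\label{LemDy}
If $X\prec_f\Lambda$ and $Y\prec_g\Lambda'$, then $V-1\prec_f\sqrt L\,\Lambda$, and
\[
\int|H_{I_0}(X,Y)|\,dm\le CL^{3/2}\Lambda\Lambda'\,\|f\|_{I_0}\|g\|_{I_0}.
\]
\end{lemma}

\begin{proof}
We have $|e^{iX_+}e^{iX_-}-e^{iX_I}|\le C|X_+||X_-|$. By unitarity, $e_I=|V_I-e^{iX_I}|$ therefore satisfies $e_I\le e_-+e_++C|X_+||X_-|$. Since $e_I\le C(\int_I|\dot X|)^2$, the sum of the $e_I$ over a generation tends to zero with the mesh. Thus $e_I\le C\min(1,q_I)$, where $q_I=\sum_{I'\in\cD(I)}|X_{I'}|^2$. It follows that $|V_I-1|^2\le Cq_I$, and \eqref{sq} gives the first claim.

The sum of the $|H_I|$ over a generation also tends to zero, so \eqref{sew} gives $|H_{I_0}|\le2\sum_I|Y_+||V_--1|$. Apply the Cauchy-Schwarz inequality, then \eqref{sq} to $Y$ and to $V-1$.
\end{proof}

As a first consequence, any solution of \eqref{inter} with $\sigma(0)=n^0$ satisfies, at each $x$ and for $t\le T+1$,
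\begin{equation}\label{Jbound}
\|J\|_{[0,t]}\le CL^{3/2}\|E\|_{[0,t]}.
\end{equation}
Indeed, build $X^0$ from $E$ and $Y^0$ from a test function $g$. As $Y^0$ is off-diagonal, $\int_0^t g\cdot J=\int\Tr\big(H_{[0,t]}(X^0,Y^0)\,n^0\big)\,dm$, and the lemma applies.

\subsection{The residual}

\begin{lemma}\label{LemRes}
Let $w$ solve $\cM w=-r^\ep$, $w(0)=0$. Then
\[
\tn w\le C\ep^{1/10}L^{3/2},\qquad \E\sup_{t\le T}\|w(t)\|^2_{L^2}\le C\ep^{1/10}L^3 .
\]
\end{lemma}

\begin{proof}
By \eqref{res} and \eqref{Jbound}, $\tn{r^\ep}\le CL^{3/2}$. The energy identity gives $\E\sup_t\|w\|_{L^2}^2\le2\tn w\,\tn{r^\ep}$, so the first bound implies the second. By \eqref{res}, \eqref{corr} and the unitarity of the Maxwell group, all terms other than $\tJ_{\ge2}$ contribute $O(\sqrt\ep)$ to $\tn w$.

Let $\vartheta(t)$ be a smooth cutoff, equal to $1$ on $[0,T]$ and to $0$ near $T+1$. Set $F=e^{-t}\dt(\vartheta\tilde P_{\ge2})$, extended by zero outside $[0,T+1]$. This extension creates no jump, since $\tilde P(0)=\tJ(0)=0$. In $L^2(\mathbb P\otimes dt\,dx)$, \eqref{MB} and \eqref{Jbound} give
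\begin{equation}\label{Fb}
\|\vartheta\tilde P_{\ge2}\|\le C\sqrt\ep,\qquad\|F\|\le CL^{3/2},\qquad\|\dt F\|\le C\ep^{-3/2}.
\end{equation}
On $[0,T]$, the remaining part of $w$ is $e^tw_1$, where the space-time Fourier transform of $w_1$ is
\[
\hat w_1(\tau,\xi)=-\big(1+i\tau+iM(\xi)\big)^{-1}(0,\hat F(\tau,\xi)).
\]
This multiplier has norm at most $1$. Put $\tau_0=\ep^{-1/10}$ and $\tau_1=\ep^{-5/3}$. We bound $\E\iint|\hat w_1|^2$ in four regions.

\begin{itemize}
\item If $|\tau|\ge\tau_0$ and $||\xi|-|\tau||\ge\tau_0$, the multiplier is at most $1/\tau_0$. The contribution is $O(\ep^{1/5}L^3)$.
\item If $|\tau|\le\tau_0$, write $F=(1+\dt)(e^{-t}\vartheta\tilde P_{\ge2})$. The contribution is $O(\tau_0^2\ep)=O(\ep^{4/5})$.
\item If $|\tau|\ge\tau_1$, the contribution is $O(\tau_1^{-2}\ep^{-3})=O(\ep^{1/3})$.
\item There remains the shell $||\xi|-|\tau||\le\tau_0$, with $\tau_0\le|\tau|\le\tau_1$.
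\end{itemize}
For fixed $\tau$, the integral of $e^{iz\cdot\xi}$ over this shell is
\[
\frac{4\pi}{|z|}\int_{|\tau|-\tau_0}^{|\tau|+\tau_0}s\sin(s|z|)\,ds=O\Big(\frac{\tau_0\tau_1}{|z|}\Big).
\]
The time Fourier transform of $F(\cdot,x)$ is a function of $\tE(\cdot,x)$ with no chaos of order $0$ or $1$. It vanishes for $x$ outside a fixed ball. Lemma~\ref{LemDec} and Young's convolution inequality therefore bound the last contribution by
\[
C\tau_0\tau_1\int_{|z|\le C}\frac{\varrho(z)^2}{|z|}\,dz\;\|F\|^2\le C\ep^{1.98-1/10-5/3}L^4\le C\ep^{1/5}.\qedhere
\]
\end{proof}

\subsection{Response of the atoms to a perturbation of the field}

In this section $x$ is fixed. For an interval $I=[t_0,t_1]\subset[0,T]$ and $f\in L^2(I,\R^3)$, set
\begin{equation}\label{dressed}
\dot X=\ep^{-1/2}(p\cdot f)\,A(t_0,t)\Gamma_t,\qquad
\dot Y=\ep^{-1/2}(p\cdot f)\,A(t_0,t)\Gamma'_t .
\end{equation}
We first show that the Plancherel bound for \eqref{free} survives the random rotations $A$. The estimate holds for all $f$ simultaneously, so $f$ may later depend on $Z$. Its proof adapts the Gaussian integration by parts proof of the noncommutative Khintchine inequality, for which see \cite{Tro}.

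\begin{lemma}\label{LemOp}
There is $C_0$ such that, if $|I|\le1$, then with probability at least $1-2\ep^4$,
\begin{equation}\label{good}
\|X_I-X^0_I\|_{L^2(m)}+\|Y_I-Y^0_I\|_{L^2(m)}\le C_0\sqrt{|I|L}\;\|f\|_I\qquad\text{for all }f .
\end{equation}
\end{lemma}

\begin{proof}
We treat $X$; for $Y$, replace $\Gamma_t$ by $\Gamma_t'$ in the next display. For $s\in I$, define an operator from $L^2(I,\R^3)$ to $L^2(m,\mathfrak H)$ by
\[
\cT(s)f=\ep^{-1/2}\int_s^{t_1}(p\cdot f(t))\,A(s,t)\Gamma_t\,dt .
\]
Define $\cT^0(s)$ in the same way without $A$, and let $S=\cT-\cT^0$. We must bound the operator norm of $S(t_0)$.

Let $q=\lceil L\rceil$. In this proof $\|\cdot\|$ is the Schatten norm of order $2q$. The operator $\cT^0(s)$ has operator norm $O(1)$ and Hilbert-Schmidt norm $O(\ep^{-1/2})$. Hence $\|\cT^0(s)\|\le C\ep^{-1/(2q)}\le C$.

Let $\Phi(S)=\|S\|^{2q}=\Tr(S^*S)^q$. H\"older's inequality gives
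\[
|\Phi'(S)[U]|\le2q\|S\|^{2q-1}\|U\|,\qquad|\Phi''(S)[U,U']|\le4q^2\|S\|^{2q-2}\|U\|\|U'\| .
\]
If $\mathcal N$ is a bounded skew-symmetric operator on $L^2(m,\mathfrak H)$, then
\begin{equation}\label{inv}
\Phi'(S)[\mathcal NS]=0,\qquad \Phi''(S)[\mathcal NS,U]=-\Phi'(S)[\mathcal NU].
\end{equation}
The second identity is the derivative of the first.

Let $\mathcal N_\alpha(s)=p_\alpha\cL_s$, $\alpha=1,2,3$. These operators are skew-symmetric and bounded. We have $S(t_1)=0$ and $\partial_sS=\ep^{-1/2}\sum_\alpha\tE_\alpha(s)\,\mathcal N_\alpha(s)(S+\cT^0)$. By \eqref{inv},
\[
\partial_s\Phi(S)=\ep^{-1/2}\sum_\alpha\tE_\alpha(s)\,\Phi'(S)[\mathcal N_\alpha(s)\cT^0].
\]
Since $\mathcal N_\alpha\cT^0$ is deterministic, \eqref{IBP} gives
\[
\partial_s\E\Phi(S)=\ep^{-1/2}\sum_{\alpha,\beta}\int_s^{t_1}c_{\alpha\beta}(s,s')\;\E\,\Phi''(S)\big[\nabla^\beta_{s'}S,\,\mathcal N_\alpha(s)\cT^0\big]\,ds' .
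\]
From \eqref{DA} and $A(s,t)=A(t,s)^{-1}$ we get
\[
\nabla^\beta_{s'}S=-\ep^{-1/2}\mathcal N\,\cT(s){\bf 1}_{[s',t_1]}=-\ep^{-1/2}\mathcal N\,(S+U').
\]
Here $\mathcal N=A(s,s')\mathcal N_\beta(s')A(s',s)$ is skew-symmetric and bounded, and $U'=\cT^0(s)-\cT(s){\bf 1}_{[s,s']}$. Using the Hilbert-Schmidt norm for the last term, $\|U'\|\le C\langle(s'-s)/\ep\rangle^{1/2}$. We apply \eqref{inv} to the term $\mathcal NS$, and then \eqref{cov}, to find
\[
|\partial_s\E\Phi(S)|\le C\,\E\big(q\|S\|^{2q-1}+q^2\|S\|^{2q-2}\big).
\]
So $y=(\E\Phi(S))^{1/q}$ satisfies $|y'|\le C(\sqrt y+q)\le C(y+q)$ wherever $y>0$. As $y(t_1)=0$, we obtain $y(t_0)\le Cq|I|$. By Markov's inequality, $\|S(t_0)\|\le e^2\sqrt{Cq|I|}$ outside an event of probability at most $e^{-4q}\le\ep^4$.
\end{proof}

The next two lemmas are deterministic, and concern $X=X^0$ from \eqref{free}. The first removes the factor $\sqrt L$ of Lemma~\ref{LemDy}. It is a variant of the nonlinear Plancherel formula for the Zakharov-Shabat system \cite{ZS,TT,AMT}. The use of analytic principal minors comes from $N\times N$ scattering theory \cite{BC}.

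\begin{lemma}\label{LemSum}
Let $X=X^0$, and set $b_I=|X_I|^2+|V_I-1|^2+|(V_I-1)_\dg|^{4/3}$. For every interval $I$,
\[
\int b_I\,dm\le C\min(1,|I|/\ep)\,\|f\|_I^2 .
\]
\end{lemma}

\begin{proof}
Since $\dot X$ is off-diagonal, $(V_I-1)_\dg=i\int_I\big(\dot X(V_I(t)-1)\big)_\dg\,dt$. As $V_I$ is bounded, this gives $b_I\le C(\int_I|\dot X|)^2\le C\ep^{-1}|I|\,\|f\|_I^2$. It remains to prove the bound $C\|f\|_I^2$ for the terms involving $V=V_I$. A time translation conjugates $V$ by a diagonal unitary matrix, so we may take $I=[0,t_1]$.

Fix $p$ and $1\le r<N$, and let $\alpha_r$ be the leading principal minor of order $r$ of $V$. Add a parameter $\nu$ to $\omega_{r+1},\dots,\omega_N$. In $\bigwedge^r\C^N$, with $e=e_1\wedge\dots\wedge e_r$, we have $\alpha_r=\langle e,\psi(t_1)\rangle$, where
\[
\dot\psi=-\frac i\ep\big(\Omega^{(r)}+\nu N^{(r)}\big)\psi+\frac i{\sqrt\ep}(p\cdot f)\,\Gamma^{(r)}\psi,\qquad\psi(0)=e .
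\]
Here $\Omega^{(r)}$ is real and diagonal, with $\Omega^{(r)}e=0$. The matrix $\Gamma^{(r)}$ is Hermitian, with $\langle e,\Gamma^{(r)}e\rangle=0$. The diagonal matrix $N^{(r)}$ counts the indices larger than $r$, so $N^{(r)}e=0$ and $N^{(r)}\ge1$ on $e^\perp$.

Thus $\alpha_r$ is entire in $\nu$, and $|\psi|\le1$ when $\im\nu\le0$. If $\im\nu=-y<0$, the component of $\psi$ in $e^\perp$ satisfies
\[
|\psi_\perp(t)|\le C\ep^{-1/2}\int_0^te^{-y(t-s)/\ep}|f(s)|\,ds .
\]
Young's inequality then gives
\[
|1-\alpha_r|\le C\ep^{-1/2}\int_I|f|\,|\psi_\perp|\,dt\le C\|f\|_I^2/y .
\]
The function $\re(1-\alpha_r)$ is harmonic, bounded and nonnegative in the lower half-plane. Write Poisson's formula at $-iy$, multiply by $y$, and let $y\to\infty$. By monotone convergence,
\[
\int_\R\re(1-\alpha_r)\,d\nu\le C\|f\|_I^2 .
\]
Since $1-\alpha_r\to0$ as $y\to\infty$, its imaginary part on $\R$ is, up to sign, the Hilbert transform of its real part. The latter lies in $[0,2]$. The theorem of M.~Riesz in $L^{4/3}$ thus gives
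\[
\int_\R|1-\alpha_r|^{4/3}\,d\nu\le C\|f\|_I^2 .
\]
By Fubini's theorem, both bounds hold with $dm$ in place of $d\nu$.

Let $s_1,\dots,s_r\le1$ be the singular values of the leading $r\times r$ block of $V$. By unitarity, each of the two adjacent off-diagonal blocks has squared norm
\[
\sum_j(1-s_j^2)\le r(1-|\alpha_r|^2)\le2r\re(1-\alpha_r).
\]
Hence $\int|V_\od|^2dm\le C\|f\|_I^2$. Next, set $\alpha_0=1$, and note that $\alpha_N=\det V=1$. Expanding the determinant gives $\alpha_r=\alpha_{r-1}V_{rr}+O(|V_\od|^2)$ for $1\le r\le N$. Therefore
\[
|V_{rr}-1|\le|1-\alpha_r|+|1-\alpha_{r-1}|+C|V_\od|^2 .
\]
All these quantities are bounded, and the lemma follows.
\end{proof}

The nonlinear part of the energy given to an atom during $I$ is measured by
\begin{equation}\label{Xi}
\Xi_I(X):=V_I^*\,\Omega\,V_I-\Omega-i[\Omega,X_I]=H_I\big(X,i[\Omega,X]\big).
\end{equation}
The second equality follows by differentiating $V_I(t)^*\Omega V_I(t)$. Lemma~\ref{LemSum} and \eqref{sew} bound $\Xi_I(X^0)$ in $L^1(m)$ with a loss $L$. We can do better because diagonal phases commute with $\Omega$.

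\begin{lemma}\label{LemFree}
If $|I_0|\le1$, then $\displaystyle\int|\Xi_{I_0}(X^0)|\,dm\le CL^{5/6}\|f\|_{I_0}^2$.
\end{lemma}

\begin{proof}
Write $X=X^0$, $\|f\|=\|f\|_{I_0}$ and $\zeta=|(V_{I_0}-iX_{I_0})_\od|$. We have
\[
\Xi=[\Omega,V-iX]+(V^*-1)[\Omega,V-1].
\]
By Lemma~\ref{LemSum}, it is enough to bound $\int\zeta\,dm$. Since $\zeta\le Cb_{I_0}^{1/2}$, we have $\int\zeta\,dm\le C\|f\|$. This suffices when $\|f\|\ge L^{-1/2}$, so we assume $\|f\|\le L^{-1/2}$.

\medskip
\emph{First step: two-photon terms.} Define the Hermitian matrices
\[
\Sigma_I=\frac i2\iint_{s<t,\ s,t\in I}[\dot X(t),\dot X(s)]_\od\,ds\,dt,
\qquad\text{so that}\qquad
\Sigma_I=\Sigma_-+\Sigma_++\frac i2[X_+,X_-]_\od .
\]
For $j\ne l$, the entry $(j,l)$ is a linear combination, over $r\notin\{j,l\}$, of the integrals
\[
\frac1\ep\iint_{I^2}{\rm sgn}(t-s)\,(p\cdot f(t))(p\cdot f(s))\,e^{i(\omega_{jr}t+\omega_{rl}s)/\ep}\,ds\,dt .
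\]
Plancherel's theorem in $(\omega_j,\omega_l)$ and the Cauchy-Schwarz inequality give
\begin{equation}\label{area}
\|\Sigma_I\|_{L^2(m)}\le C\min(1,|I|/\ep)\,\|f\|_I^2 .
\end{equation}

\emph{Second step: bisection modulo diagonal phases.} Let $U_I=\exp i(X_I+\Sigma_I)$. Let $d_I$ be the minimum of $|V_I-\Delta U_I|$ over the diagonal unitary matrices $\Delta$, and let $\Delta_I$ attain it. Then $\Delta_I$ also minimizes $|(V_IU_I^*)_\dg-\Delta|$, so
\[
|\Delta_I-1|\le2\,|(V_IU_I^*-1)_\dg|\le2\big(|(V_I-1)_\dg|+|(U_I-1)_\dg|+|V_I-1|\,|U_I-1|\big).
\]
Now $|U_I-e^{iX_I}|\le|\Sigma_I|$ and $X_I$ is off-diagonal. Hence
\begin{equation}\label{Delta}
|U_I-1|\le b_I^{1/2}+|\Sigma_I|,\qquad|\Delta_I-1|\le C\big(\min(1,b_I)^{3/4}+|\Sigma_I|\big).
\end{equation}
Put $\beta_I=b_-+b_+$ and $\gamma_I=|\Sigma_-|+|\Sigma_+|$, and let
\[
g_I=\beta_I^{5/4}+\beta_I^{1/2}\gamma_I+\gamma_I^2 .
\]
We have the three estimates
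\begin{align*}
&|V_I-\Delta_+U_+\Delta_-U_-|\le d_-+d_+,\\
&|U_+\Delta_--\Delta_-U_+|\le2\,|U_+-1|\,|\Delta_--1|\le Cg_I,\\
&\big|U_+U_--\exp\big(-\tfrac12[X_+,X_-]_\dg\big)\,U_I\big|\le Cg_I .
\end{align*}
The first follows from unitarity and the second from \eqref{Delta}. The third is trivial if $\beta_I+\gamma_I\ge1$. Otherwise it follows from the Baker-Campbell-Hausdorff expansion and the formula for $\Sigma_I$: the terms which are linear in $X_\pm,\Sigma_\pm$ or quadratic in $X_\pm$ cancel, leaving $O(\beta_I^{3/2}+\beta_I^{1/2}\gamma_I+\gamma_I^2)$.

The exponential in the third estimate is a diagonal unitary matrix. Consequently
\[
d_I\le d_-+d_++Cg_I .
\]
Since $d_I\le|V_I-U_I|\le C(\int_I|\dot X|)^2$, we may iterate indefinitely. We obtain $d_{I_0}\le C(Q^{5/4}+Q')$, where
\[
Q=\sum_{I\in\cD(I_0)}b_I,\qquad Q'=\sum_{I\in\cD(I_0)}\big(\beta_I^{1/2}\gamma_I+\gamma_I^2\big).
\]
Lemma~\ref{LemSum} and \eqref{area} give
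\[
\int Q\,dm\le CL\|f\|^2,\qquad\int Q'\,dm\le CL(\|f\|^3+\|f\|^4)\le CL^{1/2}\|f\|^2 .
\]

\emph{Third step: interpolation.} On $I_0$ we have $(\Delta U)_\od=\Delta U_\od$, and so
\[
\zeta\le d_{I_0}+|\Delta-1|\,|U-1|+|U-1-iX|\le d_{I_0}+C\big(b_{I_0}+|\Sigma_{I_0}|\big).
\]
Together with $\zeta\le Cb_{I_0}^{1/2}$, this gives
\[
\zeta\le C\min\big(b_{I_0}^{1/2},Q^{5/4}\big)+C\big(Q'+b_{I_0}+|\Sigma_{I_0}|\big).
\]
The minimum is at most $b_{I_0}^{1/6}Q^{5/6}$. By H\"older's inequality, its integral is at most $CL^{5/6}\|f\|^2$. The other terms have integral at most $CL^{1/2}\|f\|^2$.
\end{proof}

We now combine these estimates on two scales. Choose two generations of $\cD([0,T])$, with lengths
\[
h\in\big(\tfrac12L^{-7/8},L^{-7/8}\big],\qquad\ell\in\big(\tfrac12L^{-4},L^{-4}\big].
\]
Call $x$ \emph{good} if \eqref{good} holds for every interval of these two generations. This depends only on $\tE(\cdot,x)$, and
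\begin{equation}\label{bad}
\mathbb P(x\text{ is not good})\le CL^4\ep^4 .
\end{equation}

\begin{prop}\label{PropWork}
Let $x$ be good, and let $I_0=[t_0,t_0+h]\in\cD([0,T])$. Let $\sigma,J$ satisfy \eqref{inter} on $I_0$ with $E=\tE+f$, where $f\in L^2(I_0)$ is arbitrary and $|\sigma|\le|n^0|$. Put $\delta(t)=\|\sigma(t)-\tilde\sigma(t)\|_{L^2(m)}$. Then, for $t\in I_0$,
\begin{gather*}
\delta(t)\le\delta(t_0)+CL\sqrt h\,\|f\|_{I_0},\\
\Big|\int_{t_0}^tf\cdot(J-\tJ)\,ds\Big|\le C\sqrt{hL}\;\delta(t_0)\,\|f\|_{I_0}+CL^{5/6}\|f\|_{I_0}^2 .
\end{gather*}
\end{prop}

\begin{proof}
Replacing $f$ by $f{\bf 1}_{[t_0,t]}$, which makes $\delta$ constant after $t$, we may take $t=t_0+h$. Define $X,Y$ by \eqref{dressed} on $I_0$. Applying \eqref{good} to the functions $f{\bf 1}_I$ gives $X,Y\prec_f\sqrt{hL}$. Lemma~\ref{LemDy} then gives $V-1\prec_fL\sqrt h$.

The matrix $z(s)=A(t_0,s)\sigma(s)$ solves $\dot z=i[\dot X,z]$, so $z(s)=V_{I_0}(s)\sigma(t_0)V_{I_0}(s)^*$. On the other hand $A(t_0,s)\tilde\sigma(s)=\tilde\sigma(t_0)$. This proves the first estimate. It also shows that
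\[
\int_{I_0}f\cdot(J-\tJ)\,ds=\int\Tr\Big(Y_{I_0}\,(\sigma-\tilde\sigma)(t_0)+H_{I_0}(X,Y)\,\sigma(t_0)\Big)\,dm .
\]
The first term is at most $C\sqrt{hL}\,\delta(t_0)\|f\|_{I_0}$. For the second, iterate \eqref{sew} down to the length $\ell$. This involves $O(\log L)$ generations, so
\[
\int|H_{I_0}|\,dm\le C(\log L)\,hL^{3/2}\,\|f\|_{I_0}^2+\sum_{I\in\cD(I_0),\,|I|=\ell}\ \int|H_I|\,dm .
\]
Since $hL^{3/2}\le L^{5/8}$, it remains to prove that $\int|H_I|\,dm\le CL^{5/6}\|f\|_I^2$ when $|I|=\ell$.

Fix such an $I$. In \eqref{dressed}, replace $t_0$ by the left end of $I$. This conjugates $\dot X$ and $\dot Y$ by the same time-independent unitary matrix, and leaves $|H_I|$ unchanged. On $\cD(I)$, \eqref{good} now gives
\[
X^1:=X-X^0\prec_fL^{-3/2},\qquad Y^1:=Y-i[\Omega,X]=(Y-Y^0)-i[\Omega,X^1]\prec_fL^{-3/2}.
\]
By \eqref{Xi}, $H_I(X,Y)=H_I(X,Y^1)+\Xi_I(X)$. As $X\prec_f1$, Lemma~\ref{LemDy} bounds the first term in $L^1(m)$ by $C\|f\|_I^2$.

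To treat the second, let $X^{(\theta)}=X^0+\theta X^1$, $0\le\theta\le1$, and let $V$ be its propagator across $I$. Duhamel's formula gives $\partial_\theta V=iV\big(X_I^1+H_I(X^{(\theta)},X^1)\big)$. Hence
\[
\partial_\theta\,\Xi_I(X^{(\theta)})=i\big[V^*\Omega V-\Omega,\,X^1_I\big]+i\big[V^*\Omega V,\,H_I(X^{(\theta)},X^1)\big].
\]
Since $X^{(\theta)}\prec_f1$, Lemma~\ref{LemDy} bounds both terms in $L^1(m)$ by $C\|f\|_I^2$. Thus $\int|\Xi_I(X)-\Xi_I(X^0)|\,dm\le C\|f\|_I^2$, and Lemma~\ref{LemFree} completes the proof.
\end{proof}

\subsection{Stability}

\begin{theo}\label{ThMain}
Let $a^0,n^0$ satisfy \eqref{prof0}, let $(a,n)$ be given by Theorem~\ref{ThPro}, and define $\ua$ by \eqref{uapp}. For every $T>0$ there are $C,\ep_0>0$ with the following property. Let $0<\ep\le\ep_0$, and let $(u^\ep,\rho^\ep)$ solve \eqref{MB}, \eqref{data}, with $\E\|\delta^\ep\|_{L^2}^2\le1$. Set
\[
\eta_\ep=\exp\big(C|\log\ep|^{5/6}\big)\,\big(\ep^{1/10}+\E\|\delta^\ep\|^2_{L^2}\big).
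\]
\begin{itemize}
\item[(i)] The field satisfies $\ \E\sup_{t\le T}\|u^\ep(t)-\ua(t)\|^2_{L^2(\R^3)}\le\eta_\ep$.
\item[(ii)] For every $t\le T$ and every deterministic $\varphi\in L^2(dx\,dm,\mathfrak H)$,
\[
\E\Big|\iint\Tr\big(\varphi\,(\rho^\ep(t)-n(t))\big)\,dm\,dx\Big|^2\le\eta_\ep\|\varphi\|_{L^2}^2 .
\]
\item[(iii)] Suppose that $\eta_\ep\to0$. For every $t\le T$ and every symbol $b\in\mathcal C_c^\infty(\R^6,\C^{3\times3})$, in probability,
\[
\int E^\ep(t)\cdot b(x,-i\ep\nabla)E^\ep(t)\,dx\longrightarrow
\frac12\iint\Tr\Big(b(x,k)\big(W(t,x,k)+\overline{W(t,x,-k)}\big)\Big)\,dx\,dk .
\]
\end{itemize}
\end{theo}

\begin{proof}
\emph{First step: the energy estimate.} We may assume $T\ge1$. Let $f=E^\ep-\tE$ and $v=u^\ep-\tilde u-w$, with $w$ from Lemma~\ref{LemRes}. Then $\cM v=-(0,J-\tJ)$. The electric part of $v$ is $f-w_E$, so
\begin{equation}\label{ener}
\frac d{dt}\|v\|_{L^2}^2=-2\int(f-w_E)\cdot(J-\tJ)\,dx .
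\end{equation}
Both $\rho^\ep$ and $\tilde\rho$ vanish for $x$ outside a fixed ball. Split this ball into the random sets $\mathcal G$ of good points and $\mathcal B$ of the others. Define
\begin{align*}
y(t)&=\|v(t)\|_{L^2}^2+L^{-1/2}\|\rho^\ep(t)-\tilde\rho(t)\|^2_{L^2(\mathcal G,L^2(m))}+\sup_{s\le T}\|w(s)\|_{L^2}^2,\\
\mathcal E_I&=\int_I\!\int\big(|w|+{\bf 1}_{\mathcal B}|f|\big)\,|J-\tJ|\,dx\,dt .
\end{align*}
Let $I=[t_0,t_0+h]\in\cD([0,T])$, and let $y_I=\sup_Iy$. On $I$ we have
\[
\|f\|_{L^2(I\times\R^3)}\le C\sqrt{h\,y_I},\qquad\|\rho^\ep-\tilde\rho\|_{L^2(\mathcal G,L^2(m))}\le L^{1/4}\sqrt{y_I}.
\]
Apply Proposition~\ref{PropWork} at almost every $x\in\mathcal G$. By its first estimate and Minkowski's inequality, the middle term of $y$ increases on $I$ by at most $CL^{3/4}h\,y_I$. By its second estimate and \eqref{ener}, the first term increases by at most $C(L^{3/4}+L^{5/6})h\,y_I+2\mathcal E_I$. Therefore
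\[
y_I\le y(t_0)+CL^{5/6}h\,y_I+2\mathcal E_I .
\]
Now $L^{5/6}h\le L^{-1/24}$ tends to zero, so the middle term can be absorbed on the left. Iterating over the $T/h$ intervals gives, almost surely,
\begin{equation}\label{gron}
\sup_{t\le T}y(t)\le\exp(CL^{5/6})\,\big(y(0)+\mathcal E_{[0,T]}\big).
\end{equation}

\emph{Second step: expectations.} By \eqref{energy} and \eqref{Jbound}, $\tn f\le C$ and $\tn{J-\tJ}\le CL^{3/2}$. We also have $|J-\tJ|\le C\ep^{-1/2}$ pointwise, and $\E|\mathcal B|\le CL^4\ep^4$ by \eqref{bad}. With Lemma~\ref{LemRes}, this gives
\begin{gather*}
\E\,\mathcal E_{[0,T]}\le\tn w\,\tn{J-\tJ}+C\ep^{-1/2}(\E|\mathcal B|)^{1/2}\,\tn f\le C\ep^{1/10}L^3,\\
\E\,y(0)\le2\,\E\|\delta^\ep\|_{L^2}^2+C\ep^{1/10}L^3 .
\end{gather*}
On $\mathcal B$ we use the boundedness of $\rho^\ep-\tilde\rho$. After enlarging $C$, \eqref{gron} yields
\begin{equation}\label{strong}
\E\sup_{t\le T}\Big(\|u^\ep-\tilde u\|_{L^2}^2+\|\rho^\ep-\tilde\rho\|^2_{L^2(dx\,dm)}\Big)\le\tfrac14\,\eta_\ep .
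\end{equation}
Since $\tilde u-\ua=O(\ep^\infty)$, this proves (i).

\medskip
\emph{Third step: observables.} Lemma~\ref{LemAv} gives $\E\tilde\rho=n+O(\ep)$. By Lemma~\ref{LemDec} with $r=1$, the variance of $\iint\Tr(\varphi\tilde\rho)\,dm\,dx$ is at most
\[
C\|\varphi\|_{L^2}^2\int_{|z|\le C}\varrho(z)\,dz\le C\ep^{0.99}\|\varphi\|_{L^2}^2 .
\]
Together with \eqref{strong}, this proves (ii).

The operators $b(x,-i\ep\nabla)$ are uniformly bounded on $L^2$, so in (iii) we may replace $E^\ep$ by $\cZ[a]$. On a smooth amplitude times $e^{\pm ik\cdot x/\ep}$, they act as multiplication by $b(x,\pm k)$, up to $O(\ep)$ in $L^2$. Up to $O(\ep)$ in $L^1(\mathbb P)$, the left-hand side of (iii) is thus the integral, over a fixed ball, of the scalar product of two centred Gaussian fields. Its expectation is the right-hand side of (iii). By integration by parts in $k$, the covariances of these fields between $x$ and $x'$ are $O(\langle(x-x')/\ep\rangle^{-2})$. By Wick's formula, the variance of the integral is $O(\ep^3)$.
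\end{proof}

\section{The two-level case}\label{SecTwo}

Take $N=2$ and $\Gamma_{12}=1$, and let all dipoles be equal to a unit vector $p$. Define the intensity seen by the atoms and the inversion at frequency $\nu$ by
\[
\mathcal I(t,x,k)=p\cdot W(t,x,k)p,\qquad d(t,x,\nu)=\int(n_2-n_1)\,\delta(\omega_{21}-\nu)\,d\omega .
\]
Then $G$ is a scalar multiple of $p\otimes p$, and its principal value part drops out of the equation for $\mathcal I$. The system \eqref{rate}, \eqref{RT} gives
\[
(\dt+\hat k\cdot\nabla_x)\,\mathcal I=\pi|k|\,|\hat k\times p|^2\,d(t,x,|k|)\;\mathcal I,\qquad
\dt d=-2\pi\,d\int_{|k|=\nu}\mathcal I\,dS .
\]
For each frequency, this is the multidirectional form of the Frantz-Nodvik equations \cite{FN} for a saturable amplifier ($d>0$) or absorber ($d<0$). By Theorem~\ref{ThMain}, these equations describe the conservative system \eqref{MB} on every bounded time interval.

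\end{document}
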